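\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hhat}{\hat h}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
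\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title[Preperiodic points in abelian extensions and division fields]
{Preperiodic points in abelian extensions\\ and division fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polarized endomorphism of a normal projective variety of any dimension over a number field $K$. We prove that the preperiodic points defined over the maximal abelian extension of $K$ can be Zariski dense only if $f$ is postcritically finite with parabolic orbifold. The same holds for points of small canonical height, and it remains true after adjoining all torsion points of an elliptic curve over $\QQ$. This extends theorems of Dvornicich--Zannier and Ferraguti--Pagano from the line to every dimension, and to a non-abelian field. The proof uses equidistribution on a single Berkovich space to turn congruences between Galois conjugates into periodic correspondences, which are then studied through their ramification.
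\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}
Let $K$ be a number field, $k$ an algebraic closure, and $\Kab\subset k$ the maximal abelian extension of $K$. A \emph{polarized system} $(X,f,L)$ over $K$ consists of a normal, geometrically irreducible projective variety $X$ of dimension $N\ge1$, a morphism $f:X\to X$, and an ample line bundle $L$ with $f^*L\cong L^{\otimes d}$ for some $d\geq 2$. Its canonical height $\hhat:X(k)\to[0,\infty)$ satisfies $\hhat\circ f=d\,\hhat$ and vanishes exactly at the preperiodic points. Subvarieties and prime divisors are taken over $k$. A sequence is \emph{generic} if each proper closed subset contains only finitely many of its terms.

Write $e_f(D)$ for the ramification index of $f$ along a prime divisor $D$.

\begin{definition}
The map $f$ is \emph{parabolic} if there is a function $\nu$ from the prime divisors of $X$ to $\{1,2,3,\dots,\infty\}$, equal to $1$ with finitely many exceptions, such that
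\[
\nu(f(D))=e_f(D)\,\nu(D)\qquad\text{for all }D.
\]
\end{definition}

Every component of the ramification divisor $R_f$ of a parabolic map is preperiodic. Moreover $\Delta=\sum(1-1/\nu(D))D$ satisfies $f^*\Delta=\Delta+R_f$, that is, $f^*(K_X+\Delta)=K_X+\Delta$. On $\PP^1$ the parabolic maps are exactly the conjugates of $z^{\pm d}$, the conjugates of the Chebyshev polynomials $\pm T_d$, and the Latt\`es maps \cite{DH,Milnor}.

Throughout this introduction, $\Omega$ denotes one of the fields
\[
\Kab\qquad\text{or}\qquad \Kab(E_\tors),
\]
where $E$ is an elliptic curve defined over $\QQ$, or over any subfield of $K$ which has a real embedding. Our main result is this.

\begin{theorem}\label{Main}
Let $(X,f,L)$ be a polarized system over $K$. If $X(\Omega)$ contains a generic sequence $x_n$ with $\hhat(x_n)\to0$, then $f$ is parabolic. In particular, $f$ is parabolic whenever its preperiodic points in $X(\Omega)$ are Zariski dense.
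\end{theorem}

On projective space the conclusion can be made more explicit.

\begin{corollary}\label{Projective}
Let $f$ be an endomorphism of $\PP^N$ over $K$ of degree $d\ge2$ whose preperiodic points in $\PP^N(\Omega)$ are Zariski dense. Then the forward orbit of the critical hypersurface is a hypersurface of degree at most $2N+2$. The pair $(\PP^N,\Delta)$ is log Calabi--Yau, and a birational modification of it is a finite quotient of a toric log Calabi--Yau fibration over an abelian variety.
\end{corollary}

With no density assumption, we can still locate all the small points.

\begin{theorem}\label{AllPoints}
Let $(X,f,L)$ be a polarized system over $K$. There are $\varepsilon>0$, $m\ge0$, and finitely many periodic subvarieties $V_i$ such that
\[
x\in X(\Omega),\ \ \hhat(x)<\varepsilon\quad\Longrightarrow\quad f^m(x)\in\bigcup_i V_i .
\]
Each $V_i$ is either a point or has a parabolic first return map on its normalization.
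\end{theorem}

Thus a map with no parabolic periodic subvariety of positive dimension has only finitely many preperiodic points over $\Omega$. In dimension one we obtain a complete classification.

\begin{theorem}\label{Line}
Let $f\in K(z)$ have degree at least $2$.
\begin{enumerate}
\item If $f$ is not parabolic, then for some $\varepsilon>0$ only finitely many points of $\PP^1(\Kab(E_\tors))$ have $\hhat<\varepsilon$.
\item The map $f$ has infinitely many preperiodic points over $K_1^{\mathrm{ab}}(E_\tors)$ for some finite extension $K_1/K$ if and only if it is conjugate to $z^{\pm d}$ or $\pm T_d$, or is a Latt\`es map whose elliptic curve has complex multiplication or is isogenous to $E$ over $k$.
\end{enumerate}
\end{theorem}

Part (2) shows that being parabolic is not by itself sufficient for density. We do not determine which parabolic maps occur when $N\ge2$, and none of our results is effective.

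\subsection{Motivation and historical background}
The preperiodic points of $z^d$ generate cyclotomic fields, and those of a Latt\`es map with complex multiplication generate abelian extensions of a number field. One would like to know whether any essentially different dynamical system generates class fields in this way.

\begin{question}\label{TheQuestion}
Must a polarized endomorphism with a Zariski dense set of preperiodic points over $\Kab$ be parabolic?
\end{question}

Theorem \ref{Main} answers this positively. The first case is due to Dvornicich and Zannier \cite{DZ}, who showed that a polynomial with infinitely many preperiodic points in the cyclotomic closure of $K$ is conjugate to $z^d$ or $\pm T_d$. Ji, Xie and Zhang \cite{JXZ} extended this to regular polynomial endomorphisms of affine space, where they obtain a quotient of a torus endomorphism. Both proofs rest on Loxton's theorem, which is specific to cyclotomic integers.

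For $\Kab$, Looper \cite{Looper} treated certain maps of $\PP^1$ with bad reduction. Ferraguti and Pagano \cite{FP} have now settled the case of $\PP^1$:

\begin{theorem}[\cite{FP}]\label{FPthm}
If $f\in K(z)$ has degree at least $2$ and is not parabolic, then $\PP^1(\Kab)$ contains no sequence of distinct points with $\hhat\to0$.
\end{theorem}

They also prove the conjecture of Andrews and Petsche \cite{AP} on abelian backward orbits. That conjecture was obtained independently by Ji, Song and Xie \cite{JSX}, whose study of abelian backward orbits is carried out in arbitrary dimension; see also \cite{FOZ}, and \cite{GRZ} for parameter spaces. A backward orbit is at most tamely ramified at all large primes. Preperiodic points may be wildly ramified at every prime, and this is the harder of the two cases below.

The field $\QQ(E_\tors)$ was considered by Habegger \cite{Habegger}, who proved that it has the Bogomolov property for the Weil height and for the N\'eron--Tate height of $E$. As far as we know, Theorem \ref{Main} is new for $\Kab$ when $N\ge2$, already for endomorphisms of $\PP^2$, and is new for $\Kab(E_\tors)$ in every dimension.

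Our strategy comes from Baker and DeMarco \cite{BD}. When infinitely many points satisfy two conditions at once, they apply equidistribution of small points, on a Berkovich space if need be, and then convert the resulting information on the limit measure into an algebraic relation. Here the second condition is a constraint on the field of definition.

Several further ideas are borrowed. The congruences between conjugates go back to Amoroso, Dvornicich and Zannier \cite{AD,AZ}; see also \cite{BS}. The use of a supersingular prime is from \cite{Habegger}, and Sen's theorem was applied to height bounds in \cite{CT}. Playing these congruences against the equidistribution of the pairs $(x,\sigma x)$ is the method of \cite{FP}. The obstacle in higher dimension is that the dynamical Manin--Mumford conjecture is not available for subvarieties of $X\times X$, nor is there a classification of periodic correspondences. Proposition \ref{Key} replaces the first, and \S\ref{Orbifolds} replaces the second.

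\subsection{Brief overview of the proof of Theorem \ref{Main}}
We attach to $f$ an effective $\QQ$-divisor $R$, the part of the ramification which no orbifold structure can absorb. If $R=0$, then $f$ is parabolic. Fix a suitable prime $p$ of good reduction, and let $Z\subset X\times X$ be the Zariski closure of \emph{all} very small pairs satisfying a given congruence at $p$. By construction, $Z$ is mapped into itself by $f\times f$. Equidistribution shows that $Z$ reduces into the graph of a power of Frobenius. It follows that the $N$-dimensional components of $Z$ are periodic and preserve $R$.

\medskip\noindent
{\bf Case 1:} the $x_n$ have bounded ramification at $p$. A Frobenius element gives a correspondence whose two projections have different degrees. It can preserve $R$ only if $R=0$.

\medskip\noindent
{\bf Case 2:} the ramification is unbounded. Inertia gives infinitely many correspondences which reduce to the diagonal. If $R\neq0$, their common invariant functions define a fibration $X\dashrightarrow X'$ over a polarized system of smaller dimension, and $R$ is vertical. By induction the base is parabolic, and the two orbifold structures can be combined.

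\section{Arithmetic background}

\subsection{Good places}\label{GoodPlaces}
Let $(X,f,L)$ be a polarized system. Replacing $L$ by a power, we assume that $X\subset\PP^M$ and $L=\cO(1)$. Let $v$ be a finite place of $K$, with residue field $\FF_q$ of characteristic $p$ and uniformizer $\varpi$, and let $\cX$ be the closure of $X$ in $\PP^M$ over the valuation ring of $v$. We call $v$ \emph{good} if $p\nmid d$, the special fiber $\bar X$ is geometrically integral, and both $f$ and the isomorphism $f^*L\cong L^{\otimes d}$ extend to $\cX$. All but finitely many places are good.

Fix a good place $v$ and an embedding $k\subset\CC_p$ inducing it, and let $\cO$ be the valuation ring of $\CC_p$. For $|\varpi|\le|t|<1$, we write $x\equiv y\pmod t$ if $x$ and $y$ have the same image in $\PP^M(\cO/t)$. If $Q\ge1$ is a power of $q$, put $x^{(Q)}=(x_0^Q:\dots:x_M^Q)$. The $Q$-th power map is an $\FF_q$-algebra endomorphism of $\cO/t$, so it commutes with $f$ on $\bar X(\cO/t)$. Hence for $x,y\in X(k)$,
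\begin{equation}\label{Commute}
y\equiv x^{(Q)}\pmod t\quad\Longrightarrow\quad f(y)\equiv f(x)^{(Q)}\pmod t .
\end{equation}

\begin{definition}
Let $K'/K$ be finite. A point $(x,y)\in X(k)^2$ is a \emph{$(K',Q,t)$-pair} if $\gamma y\equiv(\gamma x)^{(Q)}\pmod t$ for all $\gamma\in\Gal(k/K')$.
\end{definition}

\subsection{Equidistribution of small points}
On $X\times X$ we use the height $\hhat(x,y)=\hhat(x)+\hhat(y)$. For a subvariety $V\subset X\times X$, let $\bar V$ be the geometric special fiber of its closure in $\cX\times\cX$. It has pure dimension $\dim V$.

\begin{theorem}[\cite{Yuan,CL}]\label{Equi}
Let $V\subset X\times X$ be a subvariety defined over a finite extension $K''$ of $K$, and let $z_n$ be a generic sequence in $V(k)$ with $\hhat(z_n)\to0$. Then the $\Gal(k/K'')$-orbits of the $z_n$ equidistribute on the Berkovich space $V^{\mathrm{an}}_{\CC_p}$ to a probability measure $\mu$. The generic point of each irreducible component of $\bar V$ is the reduction of a point in the support of $\mu$.
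\end{theorem}

Indeed, the canonical metric is semipositive, and $V$ has height zero by Zhang's inequalities \cite{Zhang}, so \cite[Theorem 3.1]{Yuan} applies. At a good place the canonical metric is that of the model. The limit measure then gives positive mass to the point attached to each component of the special fiber of the normalized model \cite{CL}.

\subsection{Congruences between conjugates}
Let $\Omega/K$ be any Galois extension in $k$, with group $G$. An embedding $k\subset\CC_p$ determines decomposition and inertia subgroups of $\Gal(k/K)$. Let $I\subset G$ be the image of the inertia group. A \emph{Frobenius power} is the image in $G$ of an element of the decomposition group which acts on $\overline\FF_p$ as the $Q$-th power, for some power $Q>1$ of $q$.

\begin{definition}
The extension $\Omega/K$ satisfies \emph{condition} (C) at $k\subset\CC_p$ if $G$ has a closed normal subgroup $H\supset I$ such that:
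\begin{enumerate}
\item[(C1)] $H$ is a $p$-adic Lie group, and for every open subgroup $G'\subset G$ the $G'$-conjugates of $\Lie I$ span $\Lie H$;
\item[(C2)] some Frobenius power has central image in $G/H$.
\end{enumerate}
\end{definition}

The condition is inherited by $\Omega K_1/K_1$ for any finite $K_1/K$, since $G$, $H$ and $I$ are then replaced by open subgroups.

\begin{lemma}\label{Dichotomy}
Suppose that \textup{(C)} holds at a good place, and let $x_n\in X(\Omega)$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item[(a)] There are $K'$, $Q>1$ and $t$ such that each $x_n$ has a $K$-conjugate $y_n$ for which $(x_n,y_n)$ is a $(K',Q,t)$-pair.
\item[(b)] For every $B$ there are $K'$ and $t$ with the following property. For all large $n$, some $K$-conjugate $x_n'$ of $x_n$ forms a $(K',1,t)$-pair $(x_n',y)$ with at least $B$ of its $K$-conjugates $y$.
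\end{enumerate}
\end{lemma}

\begin{proof}
Choose a characteristic open uniform subgroup $H_0$ of $H$ \cite[Chapters 4 and 8]{DDMS}. Write $H_0=\exp\Lambda$, where $\Lambda\subset\Lie H$ is a $G$-stable lattice, and put $H_i=\exp(p^i\Lambda)$. These subgroups are normal in $G$. For $i\geq 2j$, the exponential gives a $G$-equivariant group isomorphism
\begin{equation}\label{Layer}
\Lambda/p^j\Lambda\ \cong\ H_{i-j}/H_i .
\end{equation}
Let $i_n$ be the least $i\geq0$ such that $H_i$ fixes $x_n$. Then $H_{i_n}$ fixes every conjugate of $x_n$. We may assume that $i_n$ is constant or tends to infinity.

Suppose first that $i_n=i$ for all $n$, and let $\sigma$ be as in (C2). Since $H/H_i$ is finite, $\sigma$ has finitely many conjugates in $G/H_i$. Its centralizer is therefore open; let $K'$ be the corresponding field. The field $\Omega^{H_i}$ has finite ramification index at our place. If $t$ is a uniformizer for it, then $\sigma b\equiv b^Q\pmod t$ for all $b\in\Omega^{H_i}\cap\cO$. So for $\gamma\in\Gal(k/K')$ we have $\gamma\sigma x_n=\sigma\gamma x_n\equiv(\gamma x_n)^{(Q)}$. This is (a).

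Now suppose that $i_n\to\infty$. Then $H$ is infinite, so $r=\dim I>0$ by (C1). Put $\Lambda_I=\Lambda\cap\Lie I$ and $I_i=I\cap H_i$, so that $I_i=\exp(p^i\Lambda_I)$ for large $i$. Let $F$ be the completed maximal unramified extension of $K_v$, and let $e$ be its absolute ramification index. Then $I=\Gal(\Omega F/F)$. Let $F_i$ be the fixed field of $I_i$.

\medskip
{\bf Claim:} For each $j$ there is $t_j$, with $|\varpi|\le|t_j|<1$, such that for all large $i$ we have $\tau b\equiv b\pmod{t_j}$ whenever $\tau\in I_{i-j}$ and $b\in F_i\cap\cO$.
\medskip

Sen's theorem \cite{Sen} gives a constant $c$ such that $I^{ie+c}\subset I_i\subset I^{ie-c}$ for all large $i$, where superscripts denote the upper ramification filtration. Put $u=(i-j)e-c$, and choose an integer $c'\geq(2c+1)/e$. Then $I_{i-j}\subset I^u$ and $I^{u-1}\subset I_{i-j-c'}$. The Herbrand function of $J=\Gal(F_i/F)$ therefore satisfies
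\[
\psi(u)=\int_0^u[J:J^w]\,dw\ \ge\ [J:J^{u-1}]\ \ge\ |J|\,p^{-r(j+c')} .
\]
Since $\tau$ acts on $F_i$ through $J^u=J_{\psi(u)}$, we get $|\tau b-b|\le|\varpi|^{\psi(u)/|J|}$. This proves the claim.

By (C1), there are $g_1,\dots,g_s\in G$ and $c_0\ge0$ with $\sum_l\Ad(g_l)\Lambda_I\supset p^{c_0}\Lambda$. Given $B$, choose $j$ with $p^{j-c_0}\ge B$, and let $i=i_n$ be large. The abelian group $A=H_{i-j}/H_i$ acts on the conjugates of $x_n$. The stabilizer $S$ of $x_n$ does not contain $H_{i-1}/H_i$, so $A/S$ has exponent $p^j$. By \eqref{Layer}, some $\Ad(g_l)\Lambda_I$ has image of order at least $p^{j-c_0}$ in $A/S$. Hence the $I_{i-j}$-orbit of $x_n'=g_l^{-1}x_n$ has at least $B$ points.

Let $K'$ be the fixed field of the kernel of the action of $G$ on $\Lambda/p^j\Lambda$. It is a finite extension of $K$, independent of $n$. For $\gamma\in\Gal(k/K')$ and $\tau\in I_{i-j}$, the isomorphism \eqref{Layer} and the claim give $\gamma\tau x_n'=\tau\gamma x_n'\equiv\gamma x_n'\pmod{t_j}$. This is (b).
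\end{proof}

\subsection{The fields of Theorem \ref{Main}}

\begin{proposition}\label{Fields}
The extension $\Kab/K$ satisfies \textup{(C)} at every finite place. If $E/K$ has no complex multiplication over $k$, then $\Kab(E_\tors)/K$ satisfies \textup{(C)} at every place of good supersingular reduction.
\end{proposition}

\begin{proof}
The inertia subgroup $I_A$ of $A=\Gal(\Kab/K)$ is a quotient of the local unit group, so it is a $p$-adic Lie group. For the first assertion, take $H=I_A$.

For the second, $G$ embeds in $A\times\GL_2(\ZZ_p)\times\prod_{\ell\ne p}\GL_2(\ZZ_\ell)$. Put
\[
H=G\cap\bigl(I_A\times\GL_2(\ZZ_p)\times 1\bigr).
\]
This is a closed normal subgroup and a $p$-adic Lie group, and it contains $I$ because $E$ has good reduction. Some power of the Frobenius endomorphism of a supersingular curve is an integer, which gives (C2).

Let $\mathfrak m$ be the span of the $G'$-conjugates of $\Lie I$. It surjects onto $\Lie I_A$. The kernel of $\Lie H\to\Lie I_A$ lies in $0\oplus\mathfrak{sl}_2$, because $\Kab$ contains the roots of unity. So it is enough to show that $\mathfrak m\supset 0\oplus\mathfrak{sl}_2$. The Tate module $T_pE$ has two distinct Hodge--Tate weights \cite{Tate}, so no open subgroup of $I$ acts on it by scalars. Thus $\Lie I$ contains an element $(\alpha,\beta)$ with $\beta$ not scalar. The image of $G'$ in $\GL_2(\ZZ_p)$ is open \cite{Serre}. The elements $(0,g\beta g^{-1}-\beta)\in\mathfrak m$, for $g\in G'$, span a nonzero $G'$-stable subspace of $0\oplus\mathfrak{sl}_2$, and this must be the whole space.
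\end{proof}

\section{Orbifolds and correspondences}\label{Orbifolds}

In this section $(X,f,L)$ is a polarized system and we work over $k$. For a Weil divisor $D$ on $X$, put $\deg D=D\cdot L^{N-1}$. The map $f$ is finite of degree $d^N$, and the projection formula gives $\deg f^*D=d\deg D$.

\subsection{The residual ramification divisor}

\begin{lemma}\label{Invariant}
Let $\cS$ be a finite set of prime divisors such that $f(D)\in\cS$ implies $D\in\cS$. Then $f$ permutes $\cS$, and for some $m\ge1$ we have $f^m(D)=D$ and $e_{f^m}(D)=d^m$ for all $D\in\cS$.
\end{lemma}

\begin{proof}
The members of $\cS$ have disjoint nonempty sets of preimages in $\cS$. So each has exactly one preimage, and $f$ permutes $\cS$. If $m$ is the order of this permutation, then $(f^m)^*D$ is a multiple of $D$. Now compare degrees.
\end{proof}

\begin{lemma}\label{Criterion}
Let $b$ be a real-valued function on prime divisors, equal to $1$ with finitely many exceptions, such that $b(D)=e_f(D)\,b(f(D))$ for all $D$. Then $f$ is parabolic.
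\end{lemma}

\begin{proof}
Let $\cS$ be the set of $D$ such that $b\neq1$ on $D$ and on all of its iterated preimages. Lemma \ref{Invariant} applies to $\cS$, and gives $b(D)=d^mb(D)$, so $b=0$ on $\cS$. If $D\notin\cS$, then $D=f^j(D')$ with $b(D')=1$, and $b(D)=1/e_{f^j}(D')$. Take $\nu=1/b$.
\end{proof}

The next construction is a variant of the orbifolds used for semiconjugacies on $\PP^1$ by Pakovich \cite{Pakovich}. Let $Y$ be a finite disjoint union of normal projective varieties of dimension $N$, and let $\Phi:Y\to Y$ be finite and surjective. A \emph{weight} for $\Phi$ is a function $\nu$ from prime divisors to positive integers, equal to $1$ with finitely many exceptions, such that
\[
\nu(\Phi(D))\ \text{ divides }\ e_\Phi(D)\,\nu(D)\qquad\text{for all }D.
\]
The constant function $1$ is a weight, and so is the least common multiple of two weights. Define
\[
a_\Phi(D)=\inf_\nu\frac1{\nu(D)},\qquad
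\rho_\Phi(D)=e_\Phi(D)\,a_\Phi(\Phi(D))-a_\Phi(D).
\]
These numbers are rational, and the divisibility condition gives $\rho_\Phi(D)\ge0$.

\begin{lemma}\label{Residual}
We have $a_f(D)=1$ for all but finitely many $D$, so that $R=\sum_D\rho_f(D)D$ is an effective $\QQ$-divisor on $X$, defined over $K$. If $R=0$, then $f$ is parabolic. Each component of $R$ has infinitely many iterated preimages.
\end{lemma}

\begin{proof}
Let $\nu$ be a weight and put $\Delta_\nu=\sum(1-1/\nu(D))D$. The coefficient of $D$ in $R_f+\Delta_\nu-f^*\Delta_\nu$ is $e_f(D)/\nu(f(D))-1/\nu(D)\ge0$. Hence $(d-1)\deg\Delta_\nu\le\deg R_f$, and at most $2\deg R_f$ divisors have $\nu(D)>1$. Since weights are closed under $\lcm$, the same bound holds for the divisors with $a_f(D)<1$. So $R$ is a finite sum, and it is Galois invariant by construction. If $R=0$, apply Lemma \ref{Criterion} to $b=a_f$.

Suppose that the set $\cS$ consisting of $D$ and its iterated preimages is finite. For every $n$, the function equal to $n$ on $\cS$ and to $1$ elsewhere is a weight. So $a_f=0$ on $\cS$. By Lemma \ref{Invariant} we have $f(D)\in\cS$, and therefore $\rho_f(D)=0$.
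\end{proof}

\subsection{Cartesian correspondences}
Write $\Phi=f\times f$, and let $\pi_1,\pi_2:X\times X\to X$ be the projections. For $Z\subset X\times X$, put $Z(x)=\{y:(x,y)\in Z\}$.

\begin{definition}
A nonempty closed set $Z\subset X\times X$ is a \emph{cartesian correspondence} if:
\begin{enumerate}
\item both projections are finite and surjective on each irreducible component of $Z$;
\item $\Phi$ permutes the components of $Z$;
\item for general $x\in X$, the map $f$ is a bijection from $Z(x)$ to $Z(f(x))$, and the same holds for the transpose of $Z$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{Preserve}
Let $Y$ be the normalization of a cartesian correspondence. Then $\pi_1^*(f^j)^*R=\pi_2^*(f^j)^*R$ on $Y$ for all $j\ge0$.
\end{proposition}

\begin{proof}
The map $\Phi$ lifts to $Y$. Let $\pi:Y\to X$ be either projection. From $\pi\circ\Phi=f\circ\pi$ we get, for each prime divisor $P$ of $Y$,
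\begin{equation}\label{Chain}
e_\pi(\Phi(P))\,e_\Phi(P)=e_f(\pi(P))\,e_\pi(P).
\end{equation}

{\bf Claim 1:} If $D\subset X$ and $P'\subset Y$ are prime divisors with $\pi(P')=f(D)$, then there is a prime divisor $P\subset Y$ with $\pi(P)=D$ and $\Phi(P)=P'$.

\medskip
Let $T=\{(x,w)\in X\times Y:f(x)=\pi(w)\}$. A finite surjection of normal varieties is universally open, so every component of $T$ dominates a component of $Y$. It therefore has dimension $N$ and dominates the factor $X$. By (3), the image of the finite map $(\pi,\Phi):Y\to T$ contains all points of $T$ above a dense open subset of $X$. So this map is surjective. Choose a point of $T$ above the generic points of both $D$ and $P'$, lift it to $Y$, and let $P$ be its closure.

\medskip
{\bf Claim 2:} $a_\Phi(P)=e_\pi(P)\,a_f(\pi(P))$ for every $P$.

\medskip
Given a weight $\mu$ for $\Phi$, put
\[
\pi_*\mu(D)=\lcm\{e_\pi(P)\mu(P):\pi(P)=D\}.
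\]
This is a weight for $f$. Indeed, let $P'$ lie above $f(D)$, and take $P$ as in Claim 1. Then $e_\pi(P')\mu(P')$ divides $e_\pi(P')e_\Phi(P)\mu(P)$. By \eqref{Chain} this equals $e_f(D)e_\pi(P)\mu(P)$, which divides $e_f(D)\,\pi_*\mu(D)$. It follows that $e_\pi(P)a_f(\pi(P))\le a_\Phi(P)$.

Conversely, let $\nu$ be a weight for $f$. After replacing it by $\lcm(\nu,\pi_*1)$, the function $\mu(P)=\nu(\pi(P))/e_\pi(P)$ takes integer values. With $D=\pi(P)$, equation \eqref{Chain} gives
\[
\frac{e_\Phi(P)\,\mu(P)}{\mu(\Phi(P))}=\frac{e_f(D)\,\nu(D)}{\nu(f(D))}\in\ZZ .
\]
So $\mu$ is a weight for $\Phi$, and the opposite inequality follows.

\medskip
Claim 2 and \eqref{Chain} give $\rho_\Phi(P)=e_\pi(P)\rho_f(\pi(P))$. Thus $\pi^*R=\sum_P\rho_\Phi(P)P$, whichever projection $\pi$ is used. Finally, $\pi^*(f^j)^*R=(\Phi^j)^*\pi^*R$.
\end{proof}

\subsection{Invariant fibrations}
Let $\cF$ be a field with $k\subset\cF\subset k(X)$ and $f^*\cF\subset\cF$. Call a prime divisor $D$ \emph{vertical} if $\ord_D$ is nontrivial on $\cF$, and \emph{horizontal} otherwise. Since $\cF$ is algebraic over $f^*\cF$, a divisor $D$ is vertical if and only if $f(D)$ is.

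\begin{proposition}\label{Fibration}
Suppose that $R\neq0$, and that infinitely many subvarieties of $X\times X$ occur as components of cartesian correspondences. Then there is a field $\cF$ as above, algebraically closed in $k(X)$, such that $1\le\operatorname{trdeg}_k\cF<N$ and every component of $R$ is vertical.
\end{proposition}

\begin{proof}
Let $\cW$ be the set of all such components, and put
\[
\cF_0=\{u\in k(X):\ \pi_1^*u=\pi_2^*u\ \text{ on every }W\in\cW\}.
\]
Since $\Phi(\cW)\subset\cW$, we have $f^*\cF_0\subset\cF_0$. Distinct members of $\cW$ define distinct prime ideals of $k(X)\otimes_{\cF_0}k(X)$. If $k(X)$ were finite over $\cF_0$, there would be only finitely many of these. So $\operatorname{trdeg}_k\cF_0<N$. Let $\cF$ be the algebraic closure of $\cF_0$ in $k(X)$.

We now use logarithmic differentials, following Jouanolou \cite{Jouanolou}; compare \cite{Cantat}. Let $\mathcal M$ be the $\QQ$-span of the divisors $(f^j)^*R$, and let $U$ be the group of $u\in k(X)^\times$ with $\dv u\in\mathcal M$. For $u\in U$ and $W\in\cW$, Proposition \ref{Preserve} shows that $\pi_1^*u/\pi_2^*u$ has trivial divisor on the normalization of $W$. It is therefore constant, and $\pi_1^*(du/u)=\pi_2^*(du/u)$.

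Choose $u_1,\dots,u_s\in U$ such that the $du_i/u_i$ form a basis for the $k(X)$-span of the forms $du/u$ with $u\in U$. For $u\in U$, write
\[
\frac{du}{u}=\sum_i c_i\,\frac{du_i}{u_i},\qquad c_i\in k(X).
\]
The pullbacks of the $du_i/u_i$ to $W$ remain linearly independent over $k(W)$. Comparing the two pullbacks of this identity gives $c_i\in\cF_0$. Suppose that $D$ occurs in $\dv u$ but in no $\dv u_i$. Then $du/u$ has a pole along $D$, so some $c_i$ does, and $D$ is vertical. Hence only finitely many horizontal divisors occur in the divisors of elements of $U$.

The class group of $X$ over $K$ is finitely generated: apply the Mordell--Weil theorem and the theorem of the base to a resolution of $X$. As the elements of $\mathcal M$ are defined over $K$, the span of $\dv U$ has finite codimension in $\mathcal M$. So only finitely many horizontal divisors occur in elements of $\mathcal M$. But a horizontal component of $R$ would have infinitely many iterated preimages by Lemma \ref{Residual}, all horizontal and all occurring in $\mathcal M$. Thus every component of $R$ is vertical. Since $R\ne0$, this also shows that $\cF\neq k$.
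\end{proof}

The following lemma is the usual Chow reduction; compare \cite[\S4]{NZ}.

\begin{lemma}\label{Model}
The field $\cF$ of Proposition \ref{Fibration} is the function field of a normal projective variety $X'$ on which $f$ induces a polarized endomorphism $g$. The rational map $\varphi:X\dashrightarrow X'$ sends each vertical prime divisor dominantly to a prime divisor.
\end{lemma}

\begin{proof}
Put $r=N-\operatorname{trdeg}_k\cF$. Since $\cF$ is algebraically closed in $k(X)$, the closures of the general fibers of $X$ over a model of $\cF$ are irreducible, of dimension $r$ and constant degree. They identify that model birationally with a closed subvariety of the Chow variety of $X$. Let $X'$ be the normalization of this subvariety, and let $C_w$ be the cycle attached to $w\in X'$.

The condition that $x$ lie in the support of $C_w$ is closed, so it holds for $w=\varphi(x)$ wherever $\varphi$ is defined. Hence all fibers of $\varphi$ have dimension at most $r$. A vertical divisor meets the domain of $\varphi$ and does not dominate $X'$, so its image has codimension one.

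Let $g:X'\dashrightarrow X'$ be induced by $f^*|_\cF$. For general $w$ we have $f(C_w)=C_{g(w)}$, and comparing degrees gives $f_*C_w=d^rC_{g(w)}$. The condition $f_*C_w=d^rC_{w'}$ on $(w,w')$ is closed \cite[\S I.6]{Kollar}, and for given $w$ it holds for only finitely many $w'$. So the closure of the graph of $g$ is finite and birational over $X'$. By Zariski's main theorem, $g$ is a morphism. A surjective endomorphism which is the image of a polarized endomorphism under an equivariant dominant rational map is polarized \cite[Theorem 3.11]{MZ}.
\end{proof}

\section{Proof of Theorem \ref{Main}}

\subsection{From congruences to correspondences}
Fix a good place and a triple $(K',Q,t)$ as in \S\ref{GoodPlaces}. Let $S_\varepsilon$ be the set of all $(K',Q,t)$-pairs of height less than $\varepsilon$. The Zariski closure of $S_\varepsilon$ decreases with $\varepsilon$, so it is constant for small $\varepsilon$. Denote this closed set by $Z=Z(K',Q,t)$, and let $Z'$ be the union of its components of dimension $N$.

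\begin{proposition}\label{Key}
We have $\dim Z\le N$. If $Z'$ is nonempty, it is a cartesian correspondence, and every subvariety $V\subset Z'$ of dimension $s$ satisfies
\begin{equation}\label{Degrees}
(\pi_2^*L)^s\cdot V=Q^s\,(\pi_1^*L)^s\cdot V .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Gamma\subset\bar X\times\bar X$ be the graph of $x\mapsto x^{(Q)}$, and let $W$ be a component of $Z$. For every $\varepsilon>0$, the set $S_\varepsilon\cap W$ is dense in $W$. Since $W$ has only countably many subvarieties, it contains a generic sequence of $(K',Q,t)$-pairs with heights tending to $0$. Let $K''\supset K'$ be a number field over which $W$ is defined. All $K''$-conjugates of these pairs lie in the closed subset of $W^{\mathrm{an}}_{\CC_p}$ given by
\[
\max_{i,j}|x_i^Qy_j-x_j^Qy_i|\ \le\ |t|\,\max_i|x_i|^Q\,\max_j|y_j| .
\]
The limit measure of Theorem \ref{Equi} is supported on the same set. As $|t|<1$, every point of this set reduces into $\Gamma$. Therefore $\bar W\subset\Gamma$, and in particular $\dim W\le N$.

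Both projections have finite fibers on $\Gamma$. On the closure of $W$ in $\cX\times\cX$, the locus where a projection has fibers of positive dimension is closed and misses the special fiber, so it is empty. Thus the projections are finite on $W$, and they are surjective if $\dim W=N$. On $\Gamma$ we have $\pi_2^*L\cong\pi_1^*L^{\otimes Q}$. Since intersection numbers are preserved by specialization, \eqref{Degrees} follows.

By \eqref{Commute} we have $\Phi(S_\varepsilon)\subset S_{d\varepsilon}$, so $\Phi(Z)\subset Z$. Since $\Phi$ is finite and $\dim Z\le N$, also $\Phi(Z')\subset Z'$.

The reduction of $f$ has degree $d^N$, which is prime to $p$. So it is unramified on a dense open set $U\subset\bar X$, and $f$ is injective on the residue class of each point of $U$. All points of $Z'(x)$ reduce to $\bar x^{(Q)}$, where $\bar x$ is the reduction of $x$. Hence $f$ is injective on $Z'(x)$ whenever $\bar x^{(Q)}\in U$. Such points $x$ are Zariski dense in $X$, and injectivity is a constructible condition, so it holds for general $x$.

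For general $x$, the sets $Z'(x)$ and $Z'(f(x))$ both have $\deg(\pi_1|_{Z'})$ elements. So $f$ is a bijection between them. It follows that $\Phi(Z')=Z'$, and thus that $\Phi$ permutes the components of $Z'$. The argument for the transpose is the same, because $\bar x^{(Q)}$ determines $\bar x$.
\end{proof}

\subsection{The main theorem}
We prove a more general statement.

\begin{theorem}\label{General}
Let $\Omega/K$ be a Galois extension which satisfies \textup{(C)} at some embedding $k\subset\CC_p$ for infinitely many primes $p$. Let $(X,f,L)$ be a polarized system over $K$. If $X(\Omega)$ contains a generic sequence $x_n$ with $\hhat(x_n)\to0$, then $f$ is parabolic.
\end{theorem}

\begin{proof}
We use induction on $N$, allowing $K$ and $\Omega$ to vary. By Lemma \ref{Residual}, we may assume that $R\ne0$. Choose a good place at which (C) holds, and apply Lemma \ref{Dichotomy}. Note that conjugation over $K$ preserves $\hhat$, and that a sequence of conjugates of a generic sequence is generic.

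\smallskip
{\bf Case 1:} alternative (a) holds.
\smallskip

For large $n$, the pair $(x_n,y_n)$ lies in $Z=Z(K',Q,t)$. Since $x_n$ is generic, $\pi_1(Z)=X$, so $Z'$ is nonempty. Let $W$ be the normalization of a component of $Z'$, and let $m_i$ be the degree of $\pi_i:W\to X$. Taking $s=N$ in \eqref{Degrees} gives $m_2=Q^Nm_1$. Taking $s=N-1$ and using Proposition \ref{Preserve} gives
\[
m_2\deg R=(\pi_2^*L)^{N-1}\cdot\pi_2^*R=Q^{N-1}(\pi_1^*L)^{N-1}\cdot\pi_1^*R=Q^{N-1}m_1\deg R .
\]
As $Q>1$ and $\deg R>0$, this is impossible.

\smallskip
{\bf Case 2:} alternative (b) holds.
\smallskip

Given $B$, take $K'$ and $t$ as in (b), and let $Z=Z(K',1,t)$. For large $n$, the set $Z(x_n')$ has at least $B$ elements. Since $x_n'$ is generic, we have $Z(x_n')=Z'(x_n')$ and $\deg(\pi_1|_{Z'})\ge B$. As $B$ is arbitrary, infinitely many subvarieties occur as components of cartesian correspondences.

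Proposition \ref{Fibration} and Lemma \ref{Model} now give $\varphi:X\dashrightarrow X'$ and a polarized endomorphism $g$ of $X'$, with $\varphi\circ f=g\circ\varphi$ and $1\le\dim X'<N$. When $N=1$ this is absurd, which starts the induction. All these objects are defined over a finite extension $K_1$ of $K$. After discarding finitely many terms, $\varphi(x_n)$ is a generic sequence in $X'(\Omega K_1)$.

Let $\hhat_g$ be the canonical height of $g$, with $\hhat_g\circ g=d'\hhat_g$. There is a constant $C$ such that $\hhat_g\circ\varphi\le C\hhat+C$ on a dense open subset of $X$. For fixed $j$ and large $n$, we apply this at $f^j(x_n)$ and obtain
\[
(d')^j\,\hhat_g(\varphi(x_n))\le Cd^j\,\hhat(x_n)+C .
\]
Letting $n\to\infty$ and then $j\to\infty$ shows that $\hhat_g(\varphi(x_n))\to0$. By induction, $g$ is parabolic. Let $\nu'$ be the corresponding function on the prime divisors of $X'$.

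For a vertical prime divisor $D$, let $D'$ be the closure of $\varphi(D)$, and write $\ord_D|_\cF=m(D)\ord_{D'}$. Evaluating $\ord_D(f^*u)$ for $u\in\cF$ in two ways shows that $f(D)'=g(D')$ and
\begin{equation}\label{Vertical}
m(D)\,e_g(D')=e_f(D)\,m(f(D)).
\end{equation}
Define
\[
b(D)=\begin{cases}a_f(D)&\text{if $D$ is horizontal,}\\ m(D)/\nu'(D')&\text{if $D$ is vertical.}\end{cases}
\]
By generic smoothness, $m(D)=1$ for all but finitely many vertical $D$. Each $D'$ comes from finitely many $D$. So $b=1$ with finitely many exceptions.

If $D$ is horizontal, then so is $f(D)$, and $\rho_f(D)=0$ because $R$ is vertical. This says that $b(D)=e_f(D)b(f(D))$. If $D$ is vertical, the same identity follows from \eqref{Vertical} and $\nu'(g(D'))=e_g(D')\nu'(D')$. By Lemma \ref{Criterion}, $f$ is parabolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For $\Omega=\Kab$, combine Proposition \ref{Fields} with Theorem \ref{General}. If $E$ has complex multiplication, then $\Kab(E_\tors)\subset K_1^{\mathrm{ab}}$ for a finite extension $K_1/K$, and we are in the abelian case. Otherwise we use Elkies' theorem \cite{Elkies} that an elliptic curve over a number field with a real embedding has infinitely many supersingular primes, and conclude in the same way. For the last assertion, a Zariski dense subset of $X(k)$ contains a generic sequence.
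\end{proof}

Elkies' theorem is the only reason for the restriction on $E$. All our results hold for any elliptic curve over $K$ with infinitely many supersingular primes.

\section{Further consequences}

We return to the fields $\Omega$ of the introduction. Enlarging $K$ to $K_1$ replaces $\Omega$ by a field of the same kind which contains $\Omega K_1$.

\subsection{Locating the small points}

\begin{proof}[Proof of Theorem \ref{AllPoints}]
Let $T_\varepsilon=\{x\in X(\Omega):\hhat(x)<\varepsilon\}$. For all small $\varepsilon$, its Zariski closure is a fixed set $Y$. Since $f(T_\varepsilon)\subset T_{d\varepsilon}$, we have $f(Y)\subset Y$. Choose $m$ with $f^{m+1}(Y)=f^m(Y)$. Then $f$ permutes the components $V_i$ of $f^m(Y)$.

For every small $\varepsilon$, the set $f^m(T_\varepsilon)\subset T_{d^m\varepsilon}$ is dense in $f^m(Y)$. So each $V_i$ of positive dimension contains a generic sequence of $\Omega$-points with heights tending to $0$. Let $V_i$ be defined over $K_1$. Almost all of these points lift to $\Omega K_1$-points of the normalization of $V_i$. The first return map on the normalization is polarized by the pullback of $L$, and its canonical height is the pullback of $\hhat$. Now apply Theorem \ref{Main}.
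\end{proof}

\subsection{Projective space}

\begin{proof}[Proof of Corollary \ref{Projective}]
By Theorem \ref{Main}, we have $f^*\Delta=\Delta+R_f$. Since $\deg R_f=(N+1)(d-1)$, it follows that $\deg\Delta=N+1$. Every postcritical divisor has coefficient at least $1/2$ in $\Delta$, which gives the bound $2N+2$.

Let $m\geq1$ be minimal such that $m\Delta$ is integral, and let $\omega$ be a rational $m$-canonical form with divisor $-m\Delta$. Then $f^*\omega$ has the same divisor, so it is a constant multiple of $\omega$. Hence $f$ lifts to a polarized endomorphism of the normal cyclic cover $\pi:Y\to\PP^N$ obtained by extracting an $m$-th root of $\omega$. This cover has ramification index $\nu(D)$ along $D$ if $\nu(D)<\infty$, and is unramified along the other divisors. So $\pi^*(K_{\PP^N}+\Delta)=K_Y+\Delta_Y$, where $\Delta_Y$ is reduced and totally invariant.

If a reduced divisor $\Delta_Y$ is totally invariant under a polarized endomorphism and $K_Y+\Delta_Y$ is $\QQ$-Cartier, then $(Y,\Delta_Y)$ is log canonical \cite[Theorem 1.4 and Corollary 3.3]{BH}. Thus $(\PP^N,\Delta)$ is log canonical as well, and so it is log Calabi--Yau. Finally, by \cite[Theorem 1.4]{MYY}, a complex log Calabi--Yau pair with a polarized endomorphism, on a variety of klt type, has a birational modification which is a finite quotient of a toric log Calabi--Yau fibration over an abelian variety.
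\end{proof}

\subsection{The projective line}

\begin{proof}[Proof of Theorem \ref{Line}]
A sequence of distinct points on a curve is generic, so (1) follows from Theorem \ref{Main}.

For (2), we may assume by (1) that $f$ is parabolic. After conjugation, power maps and Chebyshev polynomials have infinitely many cyclotomic preperiodic points. For a Latt\`es map, the preperiodic set is $\Theta(E'_\tors)$, where $E'$ is an elliptic curve and $\Theta:E'\to\PP^1$ has degree at most $6$ \cite{Milnor}. If $E'$ has complex multiplication or is isogenous to $E$, then $E'_\tors$ is defined over $K_1^{\mathrm{ab}}(E_\tors)$ for a suitable $K_1$.

Suppose that neither holds. Let $K_1$ be any number field containing $K$ over which $E'$, $\Theta$ and all endomorphisms of $E$ are defined, and put $\Omega_1=K_1^{\mathrm{ab}}(E_\tors)$. We claim that $\Gal(k/\Omega_1)$ acts on $E'_\tors$ through an open subgroup of $\SL_2(\widehat\ZZ)$. If $E$ has no complex multiplication, then by \cite[\S6]{Serre} and Faltings' isogeny theorem \cite{Faltings}, this is true of $\Gal(k/K_1(E_\tors))$. The commutators of that group fix $\Omega_1$, and the closed commutator subgroup of an open subgroup of $\SL_2(\widehat\ZZ)$ is open. If $E$ has complex multiplication, then $\Omega_1=K_1^{\mathrm{ab}}$, and we argue in the same way from Serre's open image theorem for $E'$. This proves the claim.

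It follows that only finitely many torsion points of $E'$ have at most $6$ conjugates over $\Omega_1$. Hence only finitely many points of $\Theta(E'_\tors)$ lie in $\PP^1(\Omega_1)$.
\end{proof}

\end{document}
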